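\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Global continuation of doubly periodic gravity-capillary waves on Beltrami flows beyond overturning}
\author{Claude}
\date{Autonomous unpublished manuscript}

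\begin{document}
\maketitle

\begin{abstract}
Hilder, To and Wahl\'en recently constructed global curves of doubly periodic gravity-capillary waves on Beltrami flows. Their surfaces are graphs, and their curves may end by blow-up of the surface gradient in $C^{0,\gamma}$. Under the same hypotheses we construct global curves which may overhang and for which this alternative disappears: unless the curve is a closed loop, the wave velocity becomes unbounded or the surface approaches the bed or itself. On the part of the curve that consists of graphs, this replaces $C^{0,\gamma}$ by $C^0$. The proof combines a compactness theorem, which shows that any other breakdown concentrates Gauss curvature at a point, with a new rule for selecting curves in the two-parameter family of solutions. For small gravity and vorticity, large depth and suitable lattices, we determine some of these curves completely. They overturn and end in a wave that touches itself. This appears to be the first existence proof for overhanging, genuinely three-dimensional steady water waves.
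\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two-dimensional steady water waves can be followed from a flat surface to large amplitude, in some cases through overhanging profiles and up to a wave that touches itself. Much less is known in three dimensions, where the only non-perturbative existence result is the recent global bifurcation theorem of Hilder, To and Wahl\'en \cite{HTW}. Their waves are graphs, and one way in which their curves may end is that the surface gradient blows up in a H\"older norm. They ask whether this norm can be replaced by the supremum norm, so that the alternative means overturning, and whether overhanging three-dimensional waves exist \cite[Section 5]{HTW}. We construct global curves for which the first question has a positive answer, continue them past overturning, and settle the second question by showing that some of them do overturn.

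The setting is as follows. An inviscid fluid of unit density fills a domain $\Omega\subset\R^3$ between the bed $\{z=-d\}$ and a free surface $S$, which need not be a graph. Points are written $x=(x',z)$ with $x'=(x_1,x_2)$. Let $n$ be the outward unit normal and $\II=-\nabla_Sn$ the second fundamental form of $S$, and put $2K_M=\operatorname{tr}\II$ and $K_G=\det\II$. In a frame moving with the wave, the velocity $u$ satisfies
\begin{subequations}\label{eq:ww}
\begin{alignat}{2}
\curl u=\alpha u,\qquad \dv u&=0&&\text{in }\Omega,\label{eq:bel}\\
u\cdot n&=0&&\text{on }\partial\Omega,\label{eq:kin}\\
\tfrac12|u|^2+gz-2\sigma K_M&=Q\qquad&&\text{on }S.\label{eq:bern}
\end{alignat}
\end{subequations}
Here $g,\sigma>0$ are the coefficients of gravity and surface tension, and $\alpha\in\R$ is a constant; $\alpha=0$ is the irrotational case. On the slab $\Omega^0=\{-d<z<0\}$ there are the laminar solutions
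\[
U(c)=c_1(\cos\alpha z,-\sin\alpha z,0)+c_2(\sin\alpha z,\cos\alpha z,0),\qquad c\in\R^2 .
\]

\subsection{Problem formulation and main results}

Let $\Lambda\subset\R^2$ be the lattice generated by $\lambda_1,\lambda_2$, with period cell $B_{00}$. Its dual $\Lambda'$ is generated by $k_1,k_2$, where $k_i\cdot\lambda_j=2\pi\delta_{ij}$. Let $R(x',z)=(-x',z)$. We consider domains $\Omega=\Theta(\Omega^0)$, where $\Theta$ is a smooth orientation-preserving embedding of $\overline{\Omega^0}$ which commutes with $R$ and with translations by $\Lambda$, maps the bed onto itself, and maps $\{z=0\}$ to a surface $S\subset\{z>-d\}$. One period of $\Omega$ and of $S$ is denoted by $\Omega_{00}$ and $S_{00}$. As in \cite{LSW,HTW}, we require $u$ to be $\Lambda$-periodic with $u\circ R=-Ru$, and we impose
\begin{equation}\label{eq:int}
Q=\tfrac12|c|^2,\qquad \int_{\Omega_{00}}u_j\,dV=\int_{\Omega_{00}}U_j(c)\,dV,\quad j=1,2 .
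\end{equation}
A \emph{wave} is a smooth solution $P=(\Omega,u,c)$ of \eqref{eq:ww}--\eqref{eq:int}, and $\Sigma$ is the set of all waves. We give $\Sigma$ the topology of $C^\infty$ convergence of $(\Theta,u\circ\Theta,c)$ modulo reparameterisation. It is Hausdorff and second countable.

A wave is a \emph{graph} if $n_3>0$ on $S$, in which case $S=\{z=\eta(x')\}$. It is \emph{overhanging} if $n_3<0$ somewhere. It is \emph{genuinely three-dimensional} if $S$ is not invariant under all translations in some direction. We measure the distance from contact by
\[
\delta_b=\min_S\,(z+d),\qquad \delta_s=\inf_{x,\tilde x\in S}\bigl(|x-\tilde x|+|n(x)+n(\tilde x)|\bigr),\qquad \cN(P)=|c|+\delta_b^{-1}+\delta_s^{-1}.
\]
Thus $\delta_s\to0$ means that two parts of the surface which face each other come together. This includes degenerate contact, such as a cusp or a pinching neck.

Under the hypotheses of \cite{HTW}, a two-parameter family of small waves bifurcates from a laminar flow. Theorem 4.5 of \cite{HTW} extends it along curves of graphs, one for each direction $\hat s\in S^1$ with $\hat s_1\hat s_2\ne0$. Each curve is a closed loop, or along it $\|\nabla\eta\|_{C^{0,\gamma}}\to\infty$, $|c|\to\infty$ or $\delta_b\to0$. Our results are the following.
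\begin{itemize}
\item For each such $\hat s$ there is a global curve in $\Sigma$ which is a closed loop or along which $\cN\to\infty$. No norm of $S$ or $u$ appears among the alternatives; see Theorem \ref{thm:main}.
\item In particular, the statement of \cite[Theorem 4.5]{HTW} holds with $\|\nabla\eta\|_{C^0}$ in place of $\|\nabla\eta\|_{C^{0,\gamma}}$; see Corollary \ref{cor:graph}.
\item If the curves are selected as in \cite{HTW}, they also continue past overturning. We are then left with one further alternative, a point singularity at which the speed blows up, the Gauss curvature concentrates and the normal jumps by a definite angle; see Theorem \ref{thm:fourier}.
\item In a range of parameters that includes $\alpha=0$ and small $\alpha\neq0$, curves of the first kind overturn and end in a self-touching wave, and no other alternative occurs; see Theorem \ref{thm:over}.
\end{itemize}

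\paragraph{Selection of curves.}
The solution set is two-dimensional, so one more equation is needed to single out a curve. In \cite{HTW} this equation fixes the ratio of two Fourier coefficients of $\eta$. We instead fix the ratio of $\|K_G\|_{L^2}$ to the square of the first Fourier coefficient. The two rules give different curves, but these fill the same local family and leave the laminar flow in the same directions. The new rule says nothing about the mean curvature, so it does not by itself give compactness.

\paragraph{Refinement of alternatives.}
If $\cN$ stays bounded while the curvature or the speed blows up, rescaling gives a non-trivial entire solution of \eqref{eq:ww} with $\alpha=g=Q=0$. We prove a Liouville theorem which shows that its surface cannot be a cylinder. Hence the Gauss curvature concentrates, and the selection rule forbids this.

\paragraph{Overhanging waves.}
For $\hat s$ close to $(\pm1,0)$, the curve follows a family of planar waves carrying a transverse current. The current is tuned so that the linearisation has a three-dimensional mode in its kernel. We take the planar waves close to Crapper's. The main difficulty is to show that this mode stays simple from zero amplitude up to self-contact, which we do by a semiclassical analysis for short transverse wavelength.

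\subsection{Related results}

Small doubly periodic gravity-capillary waves were constructed in \cite{RS,CN} for $\alpha=0$, with recent refinements in \cite{BBM}, and in \cite{LSW} for Beltrami flows. From \cite{HTW} we take the idea of cutting the two-parameter family into curves and starting analytic continuation \cite{Dancer,BT} from their non-degenerate points. A $C^1$ blow-up alternative is known for forced waves in Darcy flow \cite{Nguyen}; it is explained in \cite[Section 5]{HTW} why that argument does not carry over.

In two dimensions, global branches that are allowed to overhang were constructed in \cite{CSV,WW}. Crapper's explicit capillary waves \cite{Crapper} do overhang. Their non-degeneracy is due to Okamoto and Sh\=oji \cite{OS}, and they were perturbed to positive gravity in \cite{AAW} and to finite depth in \cite{deBoeck}. With constant vorticity, overhanging and touching waves were obtained in \cite{HW}, and a computer-assisted proof in \cite{CH} follows one branch from the flat state to self-intersection. In three dimensions, Akers and Reeger \cite{AR} computed overturned waves in an approximate model by dimension breaking from planar waves. Section \ref{sec:over} follows the same strategy for the full equations. Dimension breaking from small periodic waves is proved in \cite{HTrW}.

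\subsection{Outline}

Section \ref{sec:ref} sets up local charts, and Section \ref{sec:loc} treats the local bifurcation and the selection rules. The compactness theorem and the global results are in Section \ref{sec:glob}, the overhanging waves in Section \ref{sec:over}, and open questions in Section \ref{sec:disc}. The appendices contain the continuation argument, the non-degeneracy of Crapper's waves and the spectral analysis.

\section{Reformulation of the problem}\label{sec:ref}

No single flattening covers all overhanging domains, so we flatten near each wave separately. Fix $\gamma\in(0,1)$. All functions are periodic and have the symmetries described above.

\subsection{Elliptic regularity}

We use a local form of the Schauder estimates in \cite[Appendix D]{HTW}.

\begin{lemma}\label{lem:reg}
Let $k\ge0$, and suppose that $\Omega\cap B_{2r}$ is the part of the ball $B_{2r}$ on one side of a $C^{k+1,\gamma}$ graph. If $u$ is continuous and solves \eqref{eq:bel}--\eqref{eq:kin} there, then $\|u\|_{C^{k,\gamma}(\overline\Omega\cap B_r)}\le C\sup|u|$. The constant depends only on $k$, $\gamma$, $r$ and bounds for $|\alpha|$ and for the norm of the graph.
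\end{lemma}

\begin{proof}
Let $\chi$ be a cut-off function and $v$ the Biot--Savart field of $\alpha\chi u1_\Omega$. The field $u1_\Omega$ is divergence-free, so where $\chi=1$ the difference $\curl v-\alpha u1_\Omega$ is the gradient of a harmonic function. We remove it by a smooth divergence-free correction of $v$. Then locally $u-v=\nabla\phi$, with $\Delta\phi=0$ and $\partial_n\phi=-v\cdot n$. The field $v$ is in $C^{0,\gamma}$ if $u$ is bounded, and in $C^{k,\gamma}(\overline\Omega)$ if $u\in C^{k-1,\gamma}(\overline\Omega)$. The claim follows by induction from the Schauder estimates for the Neumann problem.
\end{proof}

If $u\in C^{k,\gamma}$ and $S\in C^{k+1,\gamma}$, then \eqref{eq:bern} gives $S\in C^{k+2,\gamma}$. Therefore local bounds on $S$ in $C^{1,\gamma}$ and on $u$ in $C^0$ imply local bounds on all derivatives.

\subsection{Flattening near a wave}

Let $P=(\Omega,u,c)\in\Sigma$, and let $\pi$ be the nearest-point projection from a collar of $S$ onto $S$. Choose a smooth, periodic, $R$-equivariant vector field $N$ supported in the collar, with $N\cdot n>0$ on $S$. Unless stated otherwise, $N=e_3$ on $S$ if $P$ is a graph, and $N=n$ on $S$ if not. For small $\eta\in C^{3,\gamma}(S)$ put $\Theta_\eta=\mathrm{id}+(\eta\circ\pi)N$. We represent a velocity field $\tilde u$ on $\Theta_\eta(\Omega)$ by
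\[
\bar u=\det(D\Theta_\eta)\,D\Theta_\eta^{-1}\,\tilde u\circ\Theta_\eta .
\]
This preserves the conditions $\dv\bar u=0$ and $\bar u\cdot n=0$. The Beltrami equation becomes
\begin{equation}\label{eq:flat}
\curl(M_\eta\bar u)-\alpha\bar u=0,\qquad M_\eta=D\Theta_\eta^TD\Theta_\eta/\det D\Theta_\eta .
\end{equation}
Let $F(\bar u,\eta,\tilde c)$ consist of the left-hand side of \eqref{eq:flat} and the residuals of \eqref{eq:bern} and of the two integral conditions, pulled back by $\Theta_\eta$. It maps a neighbourhood of $(u,0,c)$ in $X\times C^{3,\gamma}(S)\times\R^2$ to $Y\times C^{1,\gamma}(S)\times\R^2$, where
\[
X=\{\bar u\in C^{2,\gamma}(\overline\Omega):\dv\bar u=0,\ \bar u\cdot n=0\text{ on }\partial\Omega\},\qquad Y=\{w\in C^{1,\gamma}(\overline\Omega):\dv w=0\}.
\]
We call this the \emph{chart} at $P$. The linearisation of the problem at a wave, for a velocity variation $\dot u$, a normal displacement $\zeta$ and $\dot c\in\R^2$, is
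\begin{subequations}\label{eq:lin}
\begin{gather}
\curl\dot u=\alpha\dot u,\ \ \dv\dot u=0\text{ in }\Omega,\qquad \dot u\cdot n=\dv_S(\zeta u)\text{ on }S,\qquad\dot u_3=0\text{ on the bed},\label{eq:lin1}\\
u\cdot\dot u+(\II(u,u)+gn_3)\zeta-\sigma(\Delta_S+|\II|^2)\zeta=c\cdot\dot c\quad\text{on }S,\label{eq:lin2}\\
\int_{\Omega_{00}}(\dot u_j-U_j(\dot c))\,dV+\int_{S_{00}}(u_j-U_j(c))\zeta\,dS=0,\quad j=1,2.\label{eq:lin3}
\end{gather}
\end{subequations}

\begin{lemma}\label{lem:chart}
Near $(u,0,c)$, the map $F$ is analytic, also in $\alpha$, and Fredholm of index two. Its zero set is homeomorphic to a neighbourhood of $P$ in $\Sigma$. At each zero, $\ker DF$ is isomorphic to the solution space of \eqref{eq:lin} at the corresponding wave.
\end{lemma}

\begin{proof}
Analyticity is clear from the formulas. Up to compact terms, $DF(u,0,c)$ is triangular, and its diagonal consists of $\curl\colon X\to Y$, the operator $\dot\eta\mapsto-\sigma\Delta_S((N\cdot n)\dot\eta)$, and a map $\R^2\to\R^2$. The last two have index zero. For the first we use Hodge theory in H\"older spaces \cite[Chapter 7]{Morrey} on $\overline\Omega/\Lambda\cong\mathbb T^2\times[0,1]$. By symmetry every $w\in Y$ has zero flux through the bed, so it is the curl of an element of $X$. The kernel consists of the fields $\nabla(b\cdot x'+\phi)$, where $b\in\R^2$ and $\phi$ is the odd periodic solution of a Neumann problem. So the index is two.

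By Lemma \ref{lem:reg}, zeros of $F$ are smooth, and their convergence in the chart implies convergence in $C^\infty$. Conversely, every surface near $S$ is $\Theta_\eta(S)$ for a unique small $\eta$.

Finally, at a zero with velocity $\tilde u$, let $\Psi=((\dot\eta\circ\pi)N)\circ\Theta_\eta^{-1}$. Put $\zeta=\Psi\cdot n$, and let $\dot u$ be the push-forward of $\dot{\bar u}$ plus $\curl(\Psi\times\tilde u)$. This is the variation of the velocity at a fixed point in space, and $n\cdot\curl(\Psi\times\tilde u)=\dv_S(\zeta\tilde u)$. The substitution is invertible and turns the equation $DF=0$ into \eqref{eq:lin}. For \eqref{eq:lin2} one uses $\partial_n\frac12|\tilde u|^2=\II(\tilde u,\tilde u)$.
\end{proof}

We call a wave \emph{regular} if the solution space of \eqref{eq:lin} is two-dimensional. Equivalently, $DF$ is onto in any chart that contains it. We also need the quantities
\[
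a_j=\frac2{|B_{00}|}\int_{\Omega_{00}}\cos(k_j\cdot x')\,dV,\qquad \cK=\frac4{|B_{00}|\det(k_1,k_2)^4}\int_{S_{00}}K_G^2\,dS .
\]
They are analytic in every chart, and their derivatives depend only on $\zeta$. For a graph, $a_j$ is the coefficient of $\cos(k_j\cdot x')$ in $\eta$. A complete surface in $\R^3$ with $K_G\equiv0$ is a cylinder \cite{HN}. Hence a wave is genuinely three-dimensional exactly when $\cK>0$.

\section{Local bifurcation}\label{sec:loc}

With $\varkappa=\sqrt{|k|^2-\alpha^2}$ and $k^\perp$ the rotation of $k$ by $\pi/2$, put $\rho(c,0)=g$ and
\[
\rho(c,k)=g+\sigma|k|^2-\frac{(c\cdot k)^2}{|k|^2}\,\varkappa\coth(\varkappa d)+\alpha\frac{(c\cdot k)(c\cdot k^\perp)}{|k|^2},\qquad k\ne0,
\]
where $\varkappa\coth(\varkappa d)=1/d$ if $\varkappa=0$. We make the following assumptions at a point $c^*\in\R^2$.
\begin{itemize}
\item[(A1)] $\alpha^2-|k|^2\ne(j\pi/d)^2$ for all $k\in\Lambda'$ and all integers $j\ge1$.
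\item[(A2)] The zeros of $\rho(c^*,\cdot)$ in $\Lambda'$ are exactly $\pm k_1$ and $\pm k_2$.
\item[(A3)] $\nabla_c\rho(c^*,k_1)$ and $\nabla_c\rho(c^*,k_2)$ are linearly independent.
\end{itemize}
These are the hypotheses of \cite[Theorem 4.5]{HTW}, with $\alpha=0$ allowed. By \cite[Sections 2 and 3]{LSW}, (A1) has the following consequence at a laminar flow. For $\dot c=0$, equations \eqref{eq:lin1} and \eqref{eq:lin3} determine $\dot u$ uniquely from $\zeta$, and the left-hand side of \eqref{eq:lin2} becomes the Fourier multiplier $\rho(c,k)$ applied to $\zeta$.

The next result is essentially \cite[Theorem 4.1]{LSW} together with \cite[Proposition 3.3]{HTW}. We repeat their argument because we need it in a slightly more precise form. Let $P^*=(\Omega^0,U(c^*),c^*)$.

\begin{proposition}\label{prop:loc}
Assume (A1)--(A3). There is an analytic family of waves $P_{\rm loc}(s)$, for small $s\in\R^2$, with $P_{\rm loc}(0)=P^*$ and $\eta=s_1\cos(k_1\cdot x')+s_2\cos(k_2\cdot x')+O(|s|^2)$. It has these properties.
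\begin{itemize}
\item[(a)] $a_j=s_j$ and $\cK=(s_1s_2\beta(s))^2$, where $\beta$ is analytic and $\beta(0)=1$.
\item[(b)] $P_{\rm loc}(s)$ is regular if $s_1s_2\ne0$. Every wave near $P^*$ which has $a_1\neq0$ and is not regular belongs to the family.
\item[(c)] For nearby $\alpha$, (A1)--(A3) hold at a point $c^*(\alpha)$, and $P_{\rm loc}$ is analytic in $(s,\alpha)$.
\end{itemize}
\end{proposition}

\begin{proof}
Use the chart at $P^*$, chosen invariant under horizontal translations, and write $\eta=s_1\cos(k_1\cdot x')+s_2\cos(k_2\cdot x')+\tilde\eta$ with $\tilde\eta$ orthogonal to the two cosines. Set aside the coefficients $f_1,f_2$ of these cosines in the Bernoulli equation. The derivative of the remaining equations in $(\bar u,\tilde\eta)$ has index zero and is injective by (A1) and (A2). So they determine $(\bar u,\tilde\eta)$ as an analytic function of $(s,c,\alpha)$, with $\tilde\eta=O(|s|^2)$.

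If $s_j=0$, this solution is invariant under translations along $\lambda_j$, so $f_j$ and $K_G$ vanish. Thus $f_j=s_j\tilde f_j$, where $\tilde f_j=\rho(c,k_j)$ at $s=0$, and $K_G$ is divisible by $s_1s_2$. By (A3), the equations $\tilde f_1=\tilde f_2=0$ determine $c$ as a function of $(s,\alpha)$. This defines $P_{\rm loc}$, and (c) follows because $\rho\to\infty$ as $|k|\to\infty$, locally uniformly in $(c,\alpha)$. Part (a) follows from
\[
K_G=s_1s_2\bigl(\det(k_1,k_2)^2\cos(k_1\cdot x')\cos(k_2\cdot x')+O(|s|)\bigr).
\]
A wave is regular exactly when $Df_1$ and $Df_2$ are independent. On the family $Df_j=s_jD\tilde f_j$, which gives the first part of (b). At a wave with $s_1\ne0$ outside the family, we have $\tilde f_1=s_2=0$ and $\tilde f_2\ne0$. Then $Df_1=s_1D\tilde f_1$ and $Df_2=\tilde f_2\,ds_2$ are independent.
\end{proof}

Fix $\hat s\in S^1$ with $\hat s_1\hat s_2\ne0$. The two selection rules are $I=0$, where $I$ is one of
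\begin{equation}\label{eq:rules}
I_G=\hat s_1^2\,\cK-\hat s_2^2\,a_1^4,\qquad I_F=\hat s_2a_1-\hat s_1a_2 .
\end{equation}
The second is the rule of \cite{HTW}. Let $\cZ=\{P\in\Sigma:I(P)=0\}$. Let $\cZ'$ be the set of regular waves in $\cZ$ at which $dI$ does not vanish identically on the solutions of \eqref{eq:lin}. In any chart, $\cZ$ is the zero set of the analytic Fredholm map $(F,I)$ of index one, and $\cZ'$ is the set of zeros where its derivative is onto.

\begin{corollary}\label{cor:arc}
For either rule, $\cZ$ contains an analytic arc $P_{\rm loc}(s(t))$, $0\le t<\varepsilon$, with $s(t)=t\hat s+O(t^2)$, which lies in $\cZ'$ for $t>0$. As $\hat s$ varies, these arcs cover all $P_{\rm loc}(s)$ with $s$ small and $s_1s_2\ne0$.
\end{corollary}

\begin{proof}
For $I_F$ take $s=t\hat s$. For $I_G$ use the coordinates $(s_1,\tilde s_2)=(s_1,s_2\beta(s))$. In them $I_G=s_1^2(\hat s_1^2\tilde s_2^2-\hat s_2^2s_1^2)$, and we take $(s_1,\tilde s_2)=t\hat s$.
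\end{proof}

\section{Global bifurcation}\label{sec:glob}

The main step is a compactness theorem, for which we need two lemmas. The first is a version of \cite[Lemma 4.4]{HTW} with a constant that does not depend on the regularity of $S$.

\begin{lemma}\label{lem:max}
If a wave satisfies $\Omega\subset\{z<z_0\}$, then $\sup_\Omega|u|\le C\sup_S|u|$, where $C$ depends only on $\alpha$, $d$, $\Lambda$ and $z_0$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of such domains, and of fields satisfying \eqref{eq:bel}--\eqref{eq:kin}, with $\sup_\Omega|u|=1$ and $\sup_S|u|<\epsilon\to0$. Put $w=(|u|-\epsilon)_+$, $e=u/|u|$ and $v=we$. Extend $w$ and $v$ by zero to $O=(\R^2/\Lambda)\times(-d,z_0+1)$.

We have $-\Delta u=\alpha^2u$. On the bed $u_3=0$, $\partial_zu_1=\alpha u_2$ and $\partial_zu_2=-\alpha u_1$, so $u\cdot\partial_zu=0$ there. Let $\varphi\ge0$ be Lipschitz and vanish where $w=0$. Testing with $\varphi e$ gives
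\begin{equation}\label{eq:test}
\int\nabla w\cdot\nabla\varphi+\int\varphi|u||\nabla e|^2=\alpha^2\int|u|\varphi .
\end{equation}
It follows that $-\Delta w\le\alpha^2$ weakly, also after even reflection across the bed. Since $\sup w\to1$, the mean value inequality bounds $\|v\|_{L^1(O)}$ from below.

Taking $\varphi=w$ in \eqref{eq:test} bounds $v$ in $H^1(O)$, because $|\nabla v|^2=|\nabla w|^2+w^2|\nabla e|^2$. Taking $\varphi=\min(w,\sqrt\epsilon)$ gives $\int_{\{w<\sqrt\epsilon\}}|\nabla w|^2\le C\sqrt\epsilon$. Since $v=(1-\epsilon/|u|)_+u$, we have
\[
|\curl v-\alpha v|+|\dv v|\le\frac{2\epsilon}{\epsilon+w}|\nabla w|.
\]
The right-hand side tends to zero in $L^2$, as one sees by treating $w<\sqrt\epsilon$ and $w\ge\sqrt\epsilon$ separately. So a subsequence of $v$ converges in $L^2(O)$ to a non-zero solution of \eqref{eq:bel} in $O$. This limit is analytic and vanishes for $z>z_0$, a contradiction.
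\end{proof}

\begin{lemma}\label{lem:liou}
Let $f\colon\R^2\to\R$ be smooth and Lipschitz, and let $\Omega=\{z<f(x')\}$. Let $u$ be a bounded smooth solution of \eqref{eq:ww} on $\overline\Omega$ with $\alpha=g=Q=0$. If $|\nabla f|\le\frac13$, or if $f$ depends only on $x_1$, then $u\equiv0$.
\end{lemma}

\begin{proof}
The Bernoulli condition reads $|u|^2=2\sigma\dv\bigl(\nabla f/\sqrt{1+|\nabla f|^2}\bigr)$. Integrating over discs gives $\int_\Delta|u|^2\,dS\le Cr$ for every surface ball $\Delta$ of radius $r$.

Let $x\in\Omega$ have distance $r$ from $S$, and let $k^x$ be the density of harmonic measure at $x$. Dahlberg's reverse H\"older inequality \cite{Dahlberg} gives $\int_\Delta(k^x)^2\,dS\le C|\Delta|^{-1}$ whenever the radius of $\Delta$ is at most a fixed small multiple of $\operatorname{dist}(x,\Delta)$. Cover $S$ by such balls, with boundedly many of radius comparable to $2^jr$ for each $j\ge0$. Since $|u|$ is bounded and subharmonic,
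\begin{equation}\label{eq:decay}
|u(x)|\le\int_S|u|k^x\,dS\le C\sum_{j\ge0}(2^jr)^{-1/2}\le C\operatorname{dist}(x,S)^{-1/2}.
\end{equation}
Write $u=\nabla\phi$. The function $\tilde\phi(x',z)=\phi(x',z+f(x'))$ solves $\dv(\mathsf a\nabla\tilde\phi)=0$ in $\{z<0\}$ with zero conormal derivative. The symmetric matrix $\mathsf a$ has eigenvalues $1$, $\lambda$ and $1/\lambda$, where $\lambda+1/\lambda=2+|\nabla f|^2$.

Suppose that $|\nabla f|\le\frac13$. Since $19/9<3/\sqrt2$, the eigenvalues lie in $[1/\lambda_0,\lambda_0]$ for some $\lambda_0<\sqrt2$. We argue as in \cite{PS}. Let $E(r)$ be the integral of $\mathsf a\nabla\tilde\phi\cdot\nabla\tilde\phi$ over the lower half-ball of radius $r$. On its hemisphere, with normal $\nu$,
\[
\lambda_0\,\mathsf a\nabla\tilde\phi\cdot\nabla\tilde\phi\ge(\mathsf a\nabla\tilde\phi\cdot\nu)^2+|\nabla_{\rm tan}\tilde\phi|^2 ,
\]
and the first non-zero Neumann eigenvalue is $2/r^2$. Integration by parts therefore gives
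\[
E(r)\le\frac r{\sqrt2}\,\|\mathsf a\nabla\tilde\phi\cdot\nu\|_{L^2}\|\nabla_{\rm tan}\tilde\phi\|_{L^2}\le\frac{\lambda_0r}{2\sqrt2}\,E'(r).
\]
So $r^{-2\sqrt2/\lambda_0}E(r)$ is non-decreasing, and $2\sqrt2/\lambda_0>2$. But \eqref{eq:decay} and the boundedness of $u$ give $E(r)\le Cr^2\log r$ for large $r$. Hence $E\equiv0$.

Suppose instead that $f=f(x_1)$. Then $u_2=\partial_2\phi$ is a bounded harmonic function with zero normal derivative. After flattening and even reflection, the De Giorgi--Moser Liouville theorem shows that it is constant, and it vanishes by \eqref{eq:decay}. So the flow is planar. Its stream function is harmonic, vanishes on the boundary, and is $O(|x|^{1/2})$ at infinity by \eqref{eq:decay}. The planar domain lies in a sector of opening less than $2\pi$, so the stream function vanishes by the Phragm\'en--Lindel\"of principle.
\end{proof}

We say that a sequence of waves $P_j$ \emph{forms a point singularity} if there are $x_j\in S_j$ and $r_j\to0$ such that the sets $S_j'=S_j\cap B_{r_j}(x_j)$ satisfy
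\[
\liminf_{j\to\infty}\int_{S_j'}|K_G|\,dS>0,\qquad\liminf_{j\to\infty}\,r_j\sup_{S_j'}|u_j|^2>0,
\]
and no closed spherical cap of radius $\arctan\frac13$ contains $n(S_j')$.

\begin{proposition}\label{prop:comp}
Let $P_j\in\Sigma$ satisfy $\cN(P_j)\le M$. Then a subsequence converges in $\Sigma$, or a subsequence forms a point singularity and has $\cK(P_j)\to\infty$.
\end{proposition}

\begin{proof}
At a highest point of $S_j$ we have $K_M\le0$, so \eqref{eq:bern} gives
\begin{equation}\label{eq:height}
z\le M^2/(2g)\quad\text{on }\overline{\Omega_j}.
\end{equation}
Let $\Xi_j$ be the maximum of $|\II|+|u_j|^2$ on $S_j$, attained at $x_j$. Lemma \ref{lem:max} gives $|u_j|^2\le C\Xi_j$ in $\Omega_j$.

The normal injectivity radius of a periodic surface is either its focal distance, or half the length of a segment that meets the surface orthogonally at both ends and nowhere else. Such a segment lies on one side of $S_j$, so the normals at its ends are opposite and its length is at least $\delta_s$. Hence $S_j$ has a tubular neighbourhood of width at least $\min(1/\Xi_j,1/(2M))$.

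If $\Xi_j$ is bounded along a subsequence, Lemma \ref{lem:reg} and the remark after it bound all derivatives. A further subsequence converges smoothly to a solution whose surface is embedded and lies above the bed. For large $j$ the $S_j$ are small normal graphs over this surface, so the limit belongs to $\Sigma$.

Now let $\Xi_j\to\infty$. Replace $\Omega_j$ by $\Xi_j(\Omega_j-x_j)$ and $u_j$ by $\Xi_j^{-1/2}u_j$. The rescaled surfaces have tubular neighbourhoods of width one, the velocities are bounded, and the bed recedes to infinity. By Lemma \ref{lem:reg}, a subsequence converges locally smoothly to a solution $(\hat\Omega,\hat u)$ of \eqref{eq:ww} with $\alpha=g=Q=0$. The field $\hat u$ is bounded, and $\hat S=\partial\hat\Omega$ is complete and properly embedded. Moreover,
\begin{equation}\label{eq:limit}
|\II(0)|+|\hat u(0)|^2=1,\qquad|n(x)+n(\tilde x)|\ge1/M\quad\text{for all }x,\tilde x\in\hat S .
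\end{equation}

\emph{The surface $\hat S$ is connected.} Otherwise write it as a disjoint union of non-empty closed sets $\hat S_0$ and $\hat S_1$. For small $\epsilon>0$, minimise $|x-\tilde x|+\epsilon|x|$ over $x\in\hat S_0$ and $\tilde x\in\hat S_1$. The open segment between the minimisers misses $\hat S$. It is orthogonal to $\hat S$ at $\tilde x$, and orthogonal up to $O(\epsilon)$ at $x$. So $n(x)+n(\tilde x)=O(\epsilon)$, contrary to \eqref{eq:limit}.

\emph{The field $\hat u$ does not vanish identically on $\hat S$.} Otherwise $\hat S$ is a complete minimal surface, and it is not a plane by \eqref{eq:limit}. Its Gauss image is then dense in the sphere by Osserman's theorem \cite{Osserman}, again contrary to \eqref{eq:limit}.

\emph{The Gauss image lies in no closed cap of radius $\arctan\frac13$.} Otherwise the projection along the axis of the cap is a covering map. Then $\hat\Omega$ is, after a rotation, the subgraph of a function with $|\nabla f|\le\frac13$, and Lemma \ref{lem:liou} gives $\hat u\equiv0$.

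\emph{The Gauss curvature of $\hat S$ does not vanish identically.} Otherwise $\hat S$ is a cylinder \cite{HN}. Its Gauss image is a connected subset of a great circle, so by \eqref{eq:limit} it lies in an arc of length less than $\pi$. After a rotation, $\hat\Omega$ is the subgraph of a Lipschitz function of $x_1$, and Lemma \ref{lem:liou} gives $\hat u\equiv0$.

The last three properties already hold on $\hat S\cap B_r(0)$ for some finite $r$; for the caps this uses compactness of the sphere. Scaling back gives a point singularity with $r_j=r/\Xi_j$, and $\cK(P_j)\ge\Xi_j^2/C$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Assume (A1)--(A3), and let $\hat s\in S^1$ with $\hat s_1\hat s_2\ne0$. The arc of Corollary \ref{cor:arc} for the rule $I_G$ extends to a continuous curve $\cD(\hat s)=\{P(t):t\ge0\}\subset\cZ$ with $P(0)=P^*$. Near each of its points the curve has an analytic reparameterisation in the chart at that point. Its waves are genuinely three-dimensional except for a discrete set of $t$.

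Either $\cD(\hat s)$ is a closed loop, or $\cN(P(t))\to\infty$ as $t\to\infty$. In the second case, at least one of the following holds along a sequence $t_j\to\infty$:
\begin{itemize}
\item[(i)] the wave velocity is unbounded, $|c|\to\infty$;
\item[(ii)] the surface approaches the bed, $\delta_b\to0$;
\item[(iii)] the surface approaches itself, $\delta_s\to0$.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:chart} and Corollary \ref{cor:arc}, Theorem \ref{thm:abs} applies to $\cZ$ and $\cZ'$. It gives a locally analytic curve which is periodic or eventually leaves every compact subset of $\cZ$. The function $\cK(P(t))$ is analytic in each local parameter and positive for small $t>0$. So its zeros are isolated.

Suppose that the curve is not periodic and that $\cN(P(t_j))\le M$ for a sequence $t_j\to\infty$. By \eqref{eq:height}, $|a_1|\le2|\Omega_{00}|/|B_{00}|\le2d+M^2/g$ along this sequence. Since $I_G=0$, it follows that $\cK(P(t_j))$ is bounded. By Proposition \ref{prop:comp}, a subsequence converges in $\cZ$, a contradiction.
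\end{proof}

\begin{corollary}\label{cor:graph}
Let $T\in(0,\infty]$ be maximal such that $P(t)$ is a graph $z=\eta(x')$ for all $t<T$. Then $\{P(t):0\le t<T\}$ is a closed loop, or along a sequence $t_j\to T$ we have
\[
\|\nabla\eta\|_{C^0}\to\infty,\qquad|c|\to\infty\qquad\text{or}\qquad\min\eta\to-d .
\]
\end{corollary}

\begin{proof}
If $T<\infty$, then $\min n_3\to0$ as $t\to T$, which is the first case. If $T=\infty$, apply Theorem \ref{thm:main} and note that $\delta_s\ge2(1+\|\nabla\eta\|_{C^0}^2)^{-1/2}$.
\end{proof}

\begin{theorem}\label{thm:fourier}
For the rule $I_F$, Theorem \ref{thm:main} and Corollary \ref{cor:graph} hold with one more alternative: there is a sequence $t_j\to\infty$ such that $\cN(P(t_j))$ is bounded and $P(t_j)$ forms a point singularity.
\end{theorem}

\begin{proof}
Repeat the two proofs. A sequence $P(t_j)$ with $t_j\to\infty$ and $\cN$ bounded has no convergent subsequence, so the second case of Proposition \ref{prop:comp} occurs.
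\end{proof}

For graphs, a point singularity means in particular that $\nabla\eta$ has no uniform modulus of continuity. So Theorem \ref{thm:fourier} also sharpens the $C^{0,\gamma}$ alternative of \cite{HTW}, for their own selection rule.

\section{Overhanging and touching waves}\label{sec:over}

In this section $\sigma=1$, $k_1=(1,0)$ and $k_2=(\mu,\ell)$, so that $\lambda_2$ is parallel to $e_2$. We take $\alpha=0$ until the proof of Theorem \ref{thm:over}, and we put $c_0=\sqrt{(1+g)\tanh d}$.

Sections \ref{sec:ref} and \ref{sec:loc} are local. The charts, the notion of regularity and the functions $a_j$ and $\cK$ still make sense if $\Theta$ is only a local diffeomorphism and $\Omega$ is the slab with the pulled-back flat metric. We call such solutions \emph{immersed waves}. They allow us to continue slightly past self-contact.

\subsection{Planar waves}

Crapper's profiles are, for $0\le A<1$ and $\xi\in\R$,
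\[
x_1=\xi-\frac{4A\sin\xi}{1+2A\cos\xi+A^2},\qquad z=\frac{2(1-A^2)}{1+2A\cos\xi+A^2}-2 .
\]
The largest inclination is $4\arctan A$, so the profile overhangs exactly when $A>\sqrt2-1$. For $0<\xi<\pi$ and $A>0$, the height $z$ increases strictly with $\xi$, while $x_1<\pi$ decreases strictly with $A$. Let $A_\sharp$ be the first value of $A$ for which $x_1$ has a zero in $(0,\pi)$. Then $\sqrt2-1<A_\sharp<\frac12$; the upper bound is seen at $\xi=2\pi/3$. The profile is embedded for $A<A_\sharp$, and it crosses the axis $x_1=0$ for $A>A_\sharp$. Also
\[
a_1=-\frac2\pi\int_0^\pi\sin(x_1)\,\partial_\xi z\,d\xi
\]
is negative for $0<A\le A_\sharp$, and $a_1/A\to-4$ as $A\to0$. Fix $A_1\in(\sqrt2-1,A_\sharp)$, and fix $A_*\in(A_\sharp,\frac12)$ so that $a_1<0$ on $(0,A_*]$.

For a planar wave, let $\tau$ be arclength on the profile, measured from $\xi=0$, and let $L$ be the length of one period. Let $q(\tau)$ be the speed and $\kappa(\tau)$ the curvature. With $q_0=q(0)$ put
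\[
p=q_0-q,\qquad W=\tfrac43q_0p+\tfrac12(\kappa-\kappa(0)).
\]

\begin{lemma}\label{lem:planar}
Let $g$ be small and $d\ge d_0(g)$. There is a smooth family $P_A$, $0\le A\le A_*$, of immersed waves independent of $x_2$, with $u_2=0$ and $q>0$. The wave $P_0$ is laminar with $c=(c_0,0)$, and the following hold.
\begin{itemize}
\item[(a)] $P_A$ is embedded for $A\le A_1$, and $P_{A_1}$ is overhanging. In $P_{A_*}$, two distinct interior points have the same image. For $A>0$, $a_1<0$ and $\kappa$ has isolated zeros.
\item[(b)] For any $V\in\R$, adding $V$ to $u_2$ and to $c_2$ gives another immersed wave. If $A>0$, the solutions of \eqref{eq:lin} at this wave that are independent of $x_2$ are spanned by the derivatives in $A$ and $V$.
\item[(c)] $|p|+|W|\le CA\tau^2$ and $W-\frac{25}{24}p^2\ge A\tau^2/C$ for $|\tau|\le L/2$.
\end{itemize}
\end{lemma}

\begin{proof}
We perturb Crapper's waves as in \cite{AAW,deBoeck}, but uniformly down to $A=0$. For $v=\sum_{j\ge1}v_j\cos j\xi$, let
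\[
x_1+iz=Z(\xi)=\xi+i(h-d)+\sum_{j\ge1}v_j\frac{\sin(j(\xi+ih))}{\sinh(jh)},\qquad-h\le\im\xi\le0,
\]
and take the velocity potential $b\re\xi$. On the real axis put $\cB=b^2/(2|Z'|^2)+gv-\kappa$, and let $[\cB]$ be its mean. Equations \eqref{eq:ww}--\eqref{eq:int} reduce to
\begin{gather}
\cB-[\cB]=0,\label{eq:p1}\\
g(h-d)=\tfrac12c_1^2-[\cB],\qquad\text{where}\quad c_1=\frac{bh}{h+\frac12\sum_jj\coth(jh)v_j^2}.\label{eq:p2}
\end{gather}
The function $\cB$ depends on $h$ only through the multiplier $j\coth(jh)$. As $h\to\infty$, this tends to $j$ and its $h$-derivative tends to zero, both exponentially. For $g=0$ and $h=\infty$, Crapper's solution of \eqref{eq:p1} is $v_j=4(-A)^j$, $b^2=(1-A^2)/(1+A^2)$.

Write $v=A\tilde v$ with $\tilde v_1=-4$, and divide \eqref{eq:p1} by $A$. At Crapper's solution, the derivative with respect to $b$ and $(\tilde v_j)_{j\ge2}$ is an isomorphism in H\"older spaces. For $A=0$ this holds because the equation reads $(j^2-b^2j)\tilde v_j=0$. For $A>0$, Lemma \ref{lem:crap} shows that the derivative in $(v,b)$ is onto with kernel spanned by $\partial_A(v,b)$, and $\partial_Av_1\ne0$.

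For small $g$ and large $h$, the implicit function theorem gives solutions $(\tilde v,b)$ on all of $[0,A_*]$. They are smooth in $(A,h)$, close to Crapper's in any fixed $C^k$ norm, and have exponentially small $h$-derivatives. For these solutions the right-hand side of \eqref{eq:p2} is bounded, and its $h$-derivative is $O(h^{-2})$. If $d\ge d_0(g)$, then \eqref{eq:p2} has a non-degenerate solution $h(A)=d+O(1/g)$, with $h(0)=d$. This defines $P_A$.

The properties in (a) hold for Crapper's waves and are stable under small perturbations. For the overlap, note that at $A=A_*$ the function $\re Z$ vanishes at an interior point $\xi$ with $0<\re\xi<\pi$, and then $Z(\xi)=Z(-\bar\xi)$. For the curvature, note that Crapper's $\kappa/A$ has two simple zeros per period.

For (b), a solution of \eqref{eq:lin} independent of $x_2$ has $\dot u_2=\dot c_2$, and its planar part does not involve $V$. Its displacement $\zeta$ comes from a unique variation of $(v,h)$. Indeed, take $\dot Z=Z'f$, where $f$ is periodic and holomorphic, $\im f=\zeta/|Z'|$ on the real axis, and $\im f$ equals a constant $\dot h$ on the bottom. The planar velocity variation is determined by $\zeta$ and $\dot c_1$. So planar solutions correspond to solutions of the linearisation of \eqref{eq:p1}--\eqref{eq:p2}, which form a line by the above.

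For (c), Crapper's speed is $q=b(1+2A\cos\xi+A^2)/(1-2A\cos\xi+A^2)$. So $p/A$ is even in $\tau$ and comparable to $\tau^2$, and this persists under the perturbation. Bernoulli's equation gives $\kappa-\kappa(0)=-q_0p+\frac12p^2+O(g)p$. Since $p<q_0$,
\[
W-\tfrac{25}{24}p^2=p\bigl(\tfrac56q_0-\tfrac{19}{24}p+O(g)\bigr)\ge p\bigl(\tfrac1{24}q_0-Cg\bigr).\qedhere
\]
\end{proof}

\subsection{The transverse linearisation}

Consider \eqref{eq:lin} at $P_A$ with transverse current $V$. Take a displacement $\zeta(\tau)e^{ij\ell x_2}$ with $j\ge1$. Periodicity means that $\zeta(\tau+L)=e^{2\pi ij\mu}\zeta(\tau)$. Then $\dot c=0$ and $\dot u=\nabla(\psi e^{ij\ell x_2})$, where $\psi$ solves $\Delta\psi=j^2\ell^2\psi$ in the planar domain. Its normal derivative vanishes on the bed and equals $(q\zeta)'+iVj\ell\zeta$ on the profile. Let $T_{j\ell}$ be the positive operator that maps Neumann data on the profile to the trace of $\psi$, and let $D=-i\partial_\tau$. Then \eqref{eq:lin2} becomes $\cL_j\zeta=0$, where
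\[
\cL_j(A,V)=D^2+j^2\ell^2+\kappa q^2-\kappa^2+gn_3-(qD+Vj\ell)\,T_{j\ell}\,(Dq+Vj\ell).
\]
This operator is self-adjoint with compact resolvent. It commutes with $\zeta\mapsto\overline{\zeta(-\tau)}$, and the symmetric variations are those fixed by this map. We assume that
\begin{equation}\label{eq:mu}
\tfrac18\le\mu-\tfrac23c_0\sqrt\ell\le\tfrac38 .
\end{equation}

\begin{proposition}\label{prop:spec}
If $\ell\ge\ell_0(g,d)$ and \eqref{eq:mu} holds, there is a continuous function $V(A)>0$ on $[0,A_*]$ with the following properties. At $V=V(A)$, the operators $\cL_j$ with $j\ge2$ are positive definite. The kernel of $\cL_1$ is spanned by one function $\zeta_A$, and $\ip{\partial_V\cL_1\zeta_A}{\zeta_A}<0$. At $A=0$ the kernel is spanned by $e^{i\mu\tau}$.
\end{proposition}

The proof is in Appendix \ref{app:spec}.

\subsection{The global curve}

\begin{theorem}\label{thm:over}
Let $\sigma=1$, let $g>0$ be sufficiently small, and let $d\ge d_0(g)$ and $\ell\ge\ell_0(g,d)$. Let $\Lambda'$ be generated by $k_1=(1,0)$ and $k_2=(\mu,\ell)$, where $\mu$ satisfies \eqref{eq:mu}. There is $\varepsilon>0$ such that for $|\alpha|<\varepsilon$, assumptions (A1)--(A3) hold at some $c^*$. Moreover, for $0<|\hat s_2|<\varepsilon$ the curve $\cD(\hat s)$ of Theorem \ref{thm:main} has these properties.
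\begin{itemize}
\item[(a)] $P(t)$ is genuinely three-dimensional for every $t>0$.
\item[(b)] $P(t)$ is overhanging for $t$ in a non-empty open set.
\item[(c)] As $t\to\infty$, $P(t)$ converges smoothly to an immersed wave whose surface touches itself.
\end{itemize}
In particular, the velocity and the curvature stay bounded, and (iii) is the only alternative of Theorem \ref{thm:main} that occurs.
\end{theorem}

\begin{proof}
Let $P^A$ be $P_A$ with the transverse current $V(A)$.

\emph{Step 1: the bifurcation point.} Let $\alpha=0$ and $c^*=(c_0,V(0))$. For wave vectors with second component $j\ell$, the function $\rho(c^*,\cdot)$ is the symbol of $\cL_j(0,V(0))$. By Proposition \ref{prop:spec}, its only zero with $j\ge1$ is $k_2$. For $k=(m,0)$ we have $\rho=0$ at $m=1$, and $\rho\ge(m-1)(m-g)>0$ for $m\ge2$. So (A2) holds. Also $\partial_{c_2}\rho(c^*,k_1)=0$, while $\partial_{c_1}\rho(c^*,k_1)$ and $\partial_{c_2}\rho(c^*,k_2)$ are non-zero, which is (A3). By Proposition \ref{prop:loc}(c), the assumptions persist for small $\alpha$.

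Translation by $\lambda_1/2$ preserves $\Sigma$ and $I_G$ and reverses the sign of $s_1$, so we may assume $\hat s_1<0$. For small $A>0$, the wave $P^A$ is not regular and has $a_1<0$ and $a_2=0$. By Proposition \ref{prop:loc}(b), it equals $P_{\rm loc}(a_1,0)$. Hence, as $(\hat s_2,\alpha)\to0$, a fixed initial piece of the arc in Corollary \ref{cor:arc} converges uniformly to an initial piece of the curve $P^A$.

\emph{Step 2: the set $\cZ$ near $P^{A_0}$, for $0<A_0\le A_*$.} Use a chart at $P^{A_0}$ with $N=n$ on $S$, invariant under translations in $x_2$. Then $DF$ commutes with averaging over $x_2$. On variations independent of $x_2$ it has index two, by the proof of Lemma \ref{lem:chart}, so it is onto by Lemma \ref{lem:planar}(b). On variations with zero average it has index zero. Its kernel there is spanned by the variation with displacement $\zeta_*=\re(\zeta_{A_0}e^{i\ell x_2})$, where we normalise $\zeta_{A_0}(-\tau)=\overline{\zeta_{A_0}(\tau)}$. Since $\cL_1$ is self-adjoint, $(0,\zeta_*,0)$ is not in the range of $DF$.

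We use three coordinates on $\ker DF$. They are $V=c_2$, the $L^2$ coefficient $\epsilon$ of $\zeta_*$ in $\eta$, and a linear functional $a$ of the $x_2$-average of $\eta$ that does not vanish on $\partial_AP_A$. The implicit function theorem solves $F=(0,f\zeta_*,0)$ for $f\in\R$ and the other unknowns as analytic functions of $(a,V,\epsilon,\alpha)$. For $\epsilon=0$ the solution is independent of $x_2$ and $f=0$. Thus $f=\epsilon\tilde f$. On the line $a=\epsilon=\alpha=0$, the value of $\tilde f$ is determined by
\[
\cL_1(A_0,V)\zeta=\tilde f\zeta_{A_0},\qquad\ip{\zeta-\zeta_{A_0}}{\zeta_{A_0}}=0 .
\]
At $V=V(A_0)$ this gives $\tilde f=0$ and $\|\zeta_{A_0}\|^2\partial_V\tilde f=\ip{\partial_V\cL_1\zeta_{A_0}}{\zeta_{A_0}}\ne0$.

So $\tilde f=0$ defines a family of immersed waves parameterised by $(a,\epsilon,\alpha)$. It contains every nearby wave that depends on $x_2$, and its members with $\epsilon\ne0$ are regular. It also contains $P^A$ for $A$ near $A_0$, because these waves are not regular.

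The first variation of $K_G$ in the direction $\zeta_*$ is $-\ell^2\kappa\zeta_*$, which does not vanish identically. Hence $\cK=(\epsilon\beta)^2$ on the family, with $\beta>0$ analytic. Since $a_1\ne0$, every zero of $I_G$ near $P^{A_0}$ depends on $x_2$, and these zeros form the two arcs
\[
\epsilon\beta=\pm(\hat s_2/\hat s_1)\,a_1^2 .
\]
For small $(\hat s_2,\alpha)$ with $\hat s_2\ne0$, the arcs are graphs over a fixed interval of $a$, and they consist of regular waves with $dI_G\ne0$. As $(\hat s_2,\alpha)\to0$, they converge uniformly to a piece of the curve $P^A$.

\emph{Step 3: joining the arcs.} Divide $[0,A_*]$ into finitely many intervals, the first covered by Step 1 and each of the others by one neighbourhood from Step 2. For small $(\hat s_2,\alpha)$, the end point of the arc over one interval lies in the next neighbourhood, and hence on one of its two arcs. We obtain a continuous path $\tilde P(A)$, $0\le A\le A_*$, of immersed waves with $I_G=0$. It starts along the arc of Corollary \ref{cor:arc} and is uniformly close to $P^A$. For $A>0$ its waves are regular, with $dI_G\ne0$ and $a_1\neq0$, and hence $\cK>0$.

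By Lemma \ref{lem:planar}(a), $\tilde P(A)$ is embedded for $A\le A_1$, overhanging at $A_1$, and not embedded at $A_*$. Let $A'\in(A_1,A_*]$ be the first value at which it is not embedded. Two distinct points of $\tilde P(A')$ have the same image. Both lie on the free surface and their normals are opposite, since otherwise the nearby immersions would also fail to be injective. So $\delta_s\to0$ as $A\uparrow A'$, and the path leaves every compact subset of $\Sigma$.

The path $\tilde P((0,A'))$ lies in the one-dimensional manifold $\cZ'$. One of its ends is at $P^*\notin\cZ'$, and the other has no limit point in $\Sigma$. It therefore covers a whole component of $\cZ'$, and this component is $\{P(t):t>0\}$. The claims follow.
\end{proof}

\section{Discussion}\label{sec:disc}

We have obtained global curves of three-dimensional waves which are not stopped by overturning, and which, unless they close up, can end only through contact or an unbounded wave velocity. Two questions remain.

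\paragraph{Point singularities.}
We have not proved that a bound on $\|\nabla\eta\|_{C^0}$, $|c|$ and $\delta_b^{-1}$ gives compactness for arbitrary waves. In Theorem \ref{thm:main}, point singularities are excluded with the help of the selection rule, and for the rule of \cite{HTW} they remain possible. By the proof of Proposition \ref{prop:comp}, the unconditional estimate would follow if Lemma \ref{lem:liou} held for every Lipschitz function $f$. We do not know whether it does.

\paragraph{The remaining alternatives.}
Outside the range of Theorem \ref{thm:over}, we do not know which alternative occurs. In particular, closed loops are not excluded in general.

\appendix
\section{Analytic continuation without a global chart}

The following is the argument of Dancer \cite{Dancer} and Buffoni and Toland \cite{BT}, arranged so that it needs only local charts.

\begin{theorem}\label{thm:abs}
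Let $\cZ$ be a second countable Hausdorff space and $\cZ'\subset\cZ$. Suppose that a neighbourhood of each point is identified with the zero set of a real-analytic Fredholm map of index one, in such a way that $\cZ'$ corresponds to the zeros where the derivative is onto. Let $P\colon[0,\varepsilon)\to\cZ$ be an injective arc with $P(t)\in\cZ'$ for $t>0$. Then an initial piece of $P$ extends to a continuous curve $[0,\infty)\to\overline{\cZ'}$, which has an analytic reparameterisation near each point in the chart at that point. This curve is periodic or eventually leaves every compact subset of $\cZ$.
\end{theorem}

\begin{proof}
Let $P_0\in\overline{\cZ'}$. A Lyapunov--Schmidt reduction describes $\cZ$ near $P_0$ as the zero set of an analytic germ $f\colon(\R^{m+1},0)\to(\R^m,0)$. Complexify $f$. Its zero set has finitely many irreducible components, and we discard those on which $Df$ is nowhere onto. Each remaining component is smooth and one-dimensional somewhere, so it is a curve. Near the origin, it meets the other components and the set where $Df$ is not onto only at the origin. It is the injective holomorphic image of a disc, by normalisation.

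If such a curve is not invariant under complex conjugation, its only real point is the origin. If it is invariant, conjugation lifts to an antiholomorphic involution of the disc, whose fixed points form an analytic arc through the centre. Hence, near $P_0$, the set $\overline{\cZ'}$ is a finite union of injective analytic arcs passing through $P_0$. Away from $P_0$ they are disjoint and lie in $\cZ'$.

Replace each point of the discrete set $\overline{\cZ'}\setminus\cZ'$ by one point for each arc through it. This gives a second countable Hausdorff one-manifold without boundary, with a proper map onto the closed set $\overline{\cZ'}$. The component containing the given arc is a circle or a line. Following it from $P(0)$ gives a periodic curve in the first case, and a curve that leaves every compact set in the second.
\end{proof}

\section{Non-degeneracy of Crapper's waves}

The next lemma is a form of a result of Okamoto and Sh\=oji \cite{OS}. We include a short proof.

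\begin{lemma}\label{lem:crap}
Let $g=0$, $h=\infty$ and $0<A<1$. At Crapper's solution, the derivative of $\cB-[\cB]$ with respect to $v$ is an isomorphism from $C^{k+2,\gamma}$ to $C^{k,\gamma}$, on even functions with zero mean.
\end{lemma}

\begin{proof}
With $w=e^{-i\xi}$ we have $Z'=1+\sum_jjv_jw^j$, which equals $(1-Aw)^2/(1+Aw)^2$ at Crapper's solution. For $\chi=\log|Z'|$ on the unit circle,
\[
\cB-\tfrac12b^2=e^{-\chi}\bigl(|\partial_\xi|\chi-b^2\sinh\chi\bigr),
\]
and this vanishes at Crapper's solution. A variation of $v$ gives $\dot\chi=\re f$, where $f=\dot Z'/Z'$ is holomorphic in the disc, has real coefficients and vanishes at $0$. The map $\dot v\mapsto\dot\chi$ is an isomorphism onto even functions with zero mean and one derivative less. So the operator has index zero, and it suffices to show that it is injective.

Suppose that $\dot\cB$ is constant. For all nearby $v$ we have $\int(\cB-\frac12b^2)\re Z'\,d\xi=0$ over a period, because $\re Z'$ and $\re(1/Z')$ have mean one and $\kappa\re Z'$ is a derivative. Hence $\dot\cB=0$, that is, $|\partial_\xi|\dot\chi=b^2\cosh(\chi)\dot\chi$. On the circle,
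\[
b^2\cosh\chi=2\Pi-b^2,\qquad\Pi(w)=\frac1{1-A^2w^2}+\frac{A^2}{w^2-A^2}.
\]
So $\Psi=wf'+(b^2-2\Pi)f$ is purely imaginary on the circle. In the disc it vanishes at $0$ and has at most simple poles at $\pm A$. By reflection it is rational with $\Psi(1/w)=-\Psi(w)$, which forces
\[
\Psi=\frac{Cw(1-w^2)}{(w^2-A^2)(1-A^2w^2)}.
\]
The homogeneous equation has the solution $f_0=w^{-b^2}(w^2-A^2)/(1-A^2w^2)$, and
\[
(f/f_0)'=Cw^{b^2}(1-w^2)(w^2-A^2)^{-2}.
\]
The left-hand side has no residue at $w=A$. The residue of the right-hand side is a non-zero multiple of $C(b^2-b^{-2})$, and $b<1$. So $C=0$ and $f$ is a multiple of $f_0$. Since $f_0$ is unbounded at $0$, we get $f=0$.
\end{proof}

\section{Proof of Proposition \ref{prop:spec}}\label{app:spec}

Here $g$ and $d$ are fixed. Constants, and $o(1)$ terms as $\ell\to\infty$, are uniform in $A$ and $\mu$. Since the family $P_A$ is smooth, $\kappa$, $q-c_0$ and their derivatives are $O(A)$, as is $L-2\pi$. Norms and inner products are those of $L^2(-L/2,L/2)$. Let $G=\sqrt{\ell^2+D^2}$, with symbol $G(m)$.

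\begin{lemma}\label{lem:ntd}
For large $\ell$ and quasi-periodic $f$,
\[
\Bigl|\ip{T_\ell f}f-\ip{G^{-1}f}f+\frac{\ip{\kappa f}f}{2\ell^2}\Bigr|\le\frac{CA}{\ell^2}\|f\|\,\|D^2G^{-2}f\|+C\Bigl(\frac A{\ell^3}+e^{-\ell/C}\Bigr)\|f\|^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathfrak a(\psi)=\int(|\nabla\psi|^2+\ell^2|\psi|^2)$ over one period of the planar domain. For every trial function $\psi$,
\[
\ip{T_\ell f}f=2\re\ip f\psi-\mathfrak a(\psi)+r^2,
\]
where $r$ is the norm of the functional $\ip f\cdot-\mathfrak a(\psi,\cdot)$ dual to $\mathfrak a$. In a fixed collar, use coordinates $(\tau,y)$, where $y$ is the distance to the profile. The integrand of $\mathfrak a$ becomes
\[
(1+\kappa y)^{-1}|\psi_\tau|^2+(1+\kappa y)(|\psi_y|^2+\ell^2|\psi|^2).
\]
Take $\psi=\psi_0=e^{-yG}G^{-1}f$, cut off inside the collar. The cut-off causes errors $O(e^{-\ell/C})\|f\|^2$. The function $\psi_0$ solves the problem with $\kappa=0$, and $\iint y^2(|\nabla\psi_0|^2+\ell^2|\psi_0|^2)\le C\ell^{-3}\|f\|^2$. So $r^2$ and the terms of second order in $\kappa y$ are within the stated error. It remains to evaluate
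\[
\iint\kappa y\,\bigl(|\partial_y\psi_0|^2+\ell^2|\psi_0|^2-|\partial_\tau\psi_0|^2\bigr)\,d\tau\,dy .
\]
The last term is $O(A\ell^{-2})\|f\|\|D^2G^{-2}f\|$. Both $-\partial_y\psi_0$ and $\ell\psi_0$ differ from $e^{-y\ell}f$ by a multiplier bounded by $C(1+y\ell)e^{-y\ell}m^2/G(m)^2$. Replacing them by $e^{-y\ell}f$ causes an error of the same size and gives $\ip{\kappa f}f/(2\ell^2)$.
\end{proof}

\emph{Step 1: the critical current.}
Lemma \ref{lem:ntd} gives $T_\ell\le\ell^{-1}+C\ell^{-2}$. Applying this with $j\ell$ in place of $\ell$, we find for $V\ge0$ that
\[
\ip{\cL_j\zeta}\zeta\ge\tfrac12\|\zeta'\|^2+\bigl(j^2\ell^2-V^2j\ell-C(1+V^2)\bigr)\|\zeta\|^2 .
\]
For $\zeta=e^{im\tau}$ with an admissible bounded $m$, and $V\ge1$, the lemma also gives
\[
\ip{\cL_1\zeta}\zeta\le\bigl(\ell^2-V^2\ell+C(1+V^2)\bigr)\|\zeta\|^2 .
\]
So there is a constant $C_0$ such that $\cL_1>0$ for $V^2\le\ell-C_0$, while $\cL_1$ has a negative eigenvalue at $V^2=\ell+C_0$. Moreover $\cL_j>0$ for $j\ge2$ and $V^2\le\ell+C_0$.

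For each $\zeta\ne0$, the function $V\mapsto\ip{\cL_1\zeta}\zeta$ is concave and positive at $V=0$. Hence the lowest eigenvalue of $\cL_1$ has exactly one positive zero $V(A)$. This zero is continuous in $A$, and $\ip{\partial_V\cL_1\zeta}\zeta<0$ for non-zero $\zeta$ in the kernel. From now on $V=V(A)$, so that $\cL_1\ge0$ and $V^2=\ell+O(1)$. It remains to study the kernel.

\emph{Step 2: expansion at the trough.}
Put $m_0=\frac23q_0\sqrt\ell$, $\omega=(1+A\ell)^{1/4}$ and
\[
\|\zeta\|_*^2=\|(D-m_0)\zeta\|^2+\omega^2\|\zeta\|^2+A\ell\|\tau\zeta\|^2 .
\]
Note that $A/\omega\le\ell^{-1/4}$. Let $f=(Dq+V\ell)\zeta$. Since $m^2/G(m)^2\le C\ell^{-1}(1+|m-m_0|)$, we have
\[
\|D(q\zeta)\|\le C\sqrt\ell\,\omega^{-1}\|\zeta\|_*,\qquad\|f\|\le C\ell^{3/2}\omega^{-1}\|\zeta\|_*,\qquad\|D^2G^{-2}f\|\le C\sqrt\ell\,\|\zeta\|_* .
\]
So Lemma \ref{lem:ntd} gives
\[
\ip{T_\ell f}f=\ip{G^{-1}f}f-\tfrac12\ell\ip{\kappa\zeta}\zeta+o(1)\|\zeta\|_*^2 .
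\]
Next write $f=(q_0D+V\ell)\zeta-D(p\zeta)$, and note that $\ip{G^{-1}D(p\zeta)}{D(p\zeta)}\le CA^2\omega^{-2}\|\zeta\|_*^2$. Define
\[
\varrho_0(m)=m^2-\frac{(q_0m+V\ell)^2}{G(m)},\qquad\vartheta_0(m)=\frac{m(q_0m+V\ell)}{G(m)},
\]
and put $\varrho=\varrho_0-\varrho_0(m_0)$ and $\vartheta=\vartheta_0-\vartheta_0(m_0)$. We have $2\vartheta_0(m_0)=\frac43q_0\ell+O(1)$ and $\kappa q^2-\kappa^2+gn_3=g+O(A)$. Collecting terms, we obtain a real number $E$, independent of $\zeta$, such that
\begin{equation}\label{eq:form}
\ip{\cL_1\zeta}\zeta=\ip{\varrho(D)\zeta}\zeta+2\re\ip{\vartheta(D)\zeta}{p\zeta}+\ell\ip{W\zeta}\zeta-E\|\zeta\|^2+o(1)\|\zeta\|_*^2 .
\end{equation}

Direct differentiation gives $\varrho'(m_0)=O(\ell^{-1/2})$, $|\varrho''|\le C$ and $\vartheta'=V\ell^3/G^3+O(1)$. For $|m|\le\ell^{3/4}$ it gives $\varrho''=3+o(1)$ and $\vartheta'=(1+o(1))\sqrt\ell$. For $|m|\ge\ell^{3/4}$ we have $\varrho\ge m^2-C\sqrt\ell\,|m|-C\ell$. With $k=m-m_0$, it follows that for all $m$
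\begin{align}
\varrho&\ge(1-o(1))k^2-o(1),&|\vartheta|&\le(1+o(1))\sqrt\ell\,|k|,\label{eq:s1}\\
|\varrho-\tfrac32k^2|&\le o(1)(1+k^2)+C\ell^{-1/2}|k|^3,&|\vartheta-\sqrt\ell\,k|&\le o(\sqrt\ell)|k|+Ck^2.\label{eq:s2}
\end{align}
Young's inequality gives
\[
2\sqrt\ell\,\|(D-m_0)\zeta\|\,\|p\zeta\|\le\tfrac{24}{25}\|(D-m_0)\zeta\|^2+\tfrac{25}{24}\ell\|p\zeta\|^2 .
\]
Together with \eqref{eq:form}, \eqref{eq:s1} and Lemma \ref{lem:planar}(c), this yields
\begin{equation}\label{eq:coer}
\|\zeta\|_*^2/C-(E+C\omega^2)\|\zeta\|^2\le\ip{\cL_1\zeta}\zeta\le C\|\zeta\|_*^2-E\|\zeta\|^2 .
\end{equation}

For $\hat\varphi\in C_c^\infty(\R)$ supported in an interval shorter than $\omega L$, let $\varphi$ be the quasi-periodic extension of $\omega^{1/2}e^{im_0\tau}\hat\varphi(\omega\tau)$. Then $\|\varphi\|_*=O(\omega)$. Since $\cL_1\ge0$, the upper bound in \eqref{eq:coer} gives $E\le C\omega^2$. The lower bound then gives $E\ge-C\omega^2$ and
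\begin{equation}\label{eq:ker}
\|\zeta\|_*\le C\omega\|\zeta\|\qquad\text{for }\zeta\in\ker\cL_1 .
\end{equation}

At $A=0$ we have $p=W=0$ and $\omega=1$, and $\cL_1$ is a multiplier on the frequencies $\mu+\mathbb Z$. By \eqref{eq:mu}, $|k|\le\frac38$ at $m=\mu$, and $|k|\ge\frac58$ at all other frequencies. Since $\frac32(\frac38)^2<(\frac58)^2$, \eqref{eq:form}--\eqref{eq:s2} show that the symbol is smallest only at $m=\mu$. So the kernel is spanned by $e^{i\mu\tau}$.

\emph{Step 3: simplicity.}
We use the harmonic approximation of semiclassical analysis \cite{Simon}, in the form of a compactness argument. Suppose that along a sequence with $\ell\to\infty$ the kernel contains two orthonormal functions $\zeta^1,\zeta^2$. Put $y=\omega\tau$ and $\hat\zeta^i(y)=\omega^{-1/2}e^{-im_0\tau}\zeta^i(\tau)$.

After passing to a subsequence, $A$, $E/\omega^2$ and $\mu-\frac23c_0\sqrt\ell$ converge, the last two to limits $E_\infty$ and $\nu\in[\frac18,\frac38]$. We may also assume that $\omega$ converges or tends to infinity. Since $W/A$ is smooth, even and zero at $\tau=0$, the potentials $\omega^{-2}\ell W(y/\omega)$ converge locally uniformly to a continuous function $W_\infty$. By \eqref{eq:ker}, the $\hat\zeta^i$ are bounded in $H^1$ over one period. If $\omega\to\infty$, then $A\ell/\omega^4\to1$, so $y\hat\zeta^i$ is bounded in $L^2$ as well. In both cases a subsequence converges in $L^2$, and the two limits are linearly independent.

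Polarise \eqref{eq:form}, and apply it to $\zeta=\zeta^i$ and a test function $\varphi$ as above. We have $\|(D-m_0)^j\varphi\|=O(\omega^j)$, $\|p\varphi\|=O(A\omega^{-2})$ and $\|p(D-m_0)\varphi\|=O(A\omega^{-1})$. Also $\sqrt\ell\,\|p\zeta\|=O(\omega)$ by \eqref{eq:ker}, and $\omega=o(\sqrt\ell)$. So \eqref{eq:s1} and \eqref{eq:s2} give
\[
\|\varrho(D)\varphi-\tfrac32(D-m_0)^2\varphi\|=o(\omega^2),\qquad|\ip{\vartheta(D)\zeta}{p\varphi}|+|\ip{p\zeta}{\vartheta(D)\varphi}|\le\frac{C\sqrt\ell A}\omega+o(\omega^2).
\]
Finally, $\sqrt\ell A/\omega^3\le\sqrt A/\omega\to0$. Dividing by $\omega^2$, we find that both limits solve
\[
-\tfrac32\hat\zeta''+W_\infty\hat\zeta=E_\infty\hat\zeta\quad\text{on }\R .
\]
Their Wronskian is therefore a non-zero constant.

If $\omega\to\infty$, both limits are in $H^1(\R)$, so the Wronskian is integrable, a contradiction. If $\omega$ stays bounded, then $A\sqrt\ell\to0$, and hence $2\pi\mu-m_0L\to2\pi\nu$. Both limits are then quasi-periodic with multiplier $e^{2\pi i\nu}$. The Wronskian is multiplied by $e^{4\pi i\nu}\ne1$ over one period, again a contradiction. So the kernel is one-dimensional for all large $\ell$. \qed

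\end{document}
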